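\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fr}[1]{\langle #1\rangle}

\title{Two-color Gallai numbers grow super-exponentially\\ for patterns of subexponential diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be any set of $k$ integers with diameter $2^{o(k)}$. We construct a two-coloring of the first $2^{\omega(k)}$ positive integers in which no homothetic copy of $P$ is monochromatic. If the diameter is polynomial in $k$, the colored interval has length $\exp(k^{\Omega(\log k)})$. We also obtain sequences of length $\exp(k^{(\log k)/75})$ whose gaps are all $1$ or $2$ and which contain no $k$-term arithmetic progression, improving the bound $\Omega(2^k/k^2)$ of Fox and Schildkraut.
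\end{abstract}

\section{Introduction}

For a finite set $P\subset\Z$, the two-color {\it Gallai number} $G(P)$ is the least $N$ for which every two-coloring of $[N]=\{1,\ldots,N\}$ contains a monochromatic set $x+dP$ with $d$ a positive integer. These numbers are finite by van der Waerden's theorem. For $P=[k]$ we get the van der Waerden number $w(k;2)$, for which Gowers \cite{Gowers} proved an upper bound that is a tower of bounded height. Other patterns have been used to bound Hales--Jewett numbers (see \cite{Mouhib}).

The local lemma of Erd\H{o}s and Lov\'asz \cite{EL} shows that $G(P)\geq 2^{(1-o(1))k}$ for every pattern $P$ with $k$ elements. Going substantially beyond this random bound was a long-standing problem even for arithmetic progressions. Berlekamp's algebraic construction \cite{Berlekamp}, extended to all $k$ by Campos, Fox, and Schildkraut \cite{CFS}, gives $w(k;2)=\Omega(k2^k)$, and Erd\H{o}s offered a prize for deciding whether the growth is super-exponential. Fox and Hunter \cite{FH} showed that it is with three colors. A subsequent preprint of OpenAI \cite{OpenAI} proves $w(k;2)>k^{ck}$.

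These results give nothing for a pattern that contains no long arithmetic progression. We prove that super-exponential growth needs no additive structure in the pattern. It is enough that the {\it diameter} $\max P-\min P$ is subexponential.

\begin{thm}\label{gallai}
Let $P$ be a set of $k$ integers with diameter $H\geq 2$, and let $R=k/\log H$. If $R$ is sufficiently large, then
\[G(P)>\exp\left(kR^{(\log R)/70}\right).\]
\end{thm}

\noindent Trivially $G(P)>H$. Hence, a pattern with $G(P)=2^{O(k)}$ must have diameter $2^{\Theta(k)}$. If $H=k^{O(1)}$, as for the first $k$ squares or the first $k$ primes, then $R=k^{1-o(1)}$ and $\log G(P)$ grows faster than any power of $k$. In particular, $w(k;2)>\exp(k^{(\log k)/75})$ for large $k$.

The main step is Lemma \ref{labeling}. It labels the integers so that two competing properties hold: no label repeats many times along a progression, unless the common difference is enormous, and yet progressions display very few different sequences of labels. Giving each label a random color then works by a union bound.

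The first property alone can be obtained from Rankin's construction \cite{Rankin}, which repeatedly applies Behrend's idea \cite{Behrend} of replacing a number by the sum of the squares of its digits. However, the digits wrap around along a typical progression, and each squaring can square the number of parameters needed to describe the resulting carries. Our new ingredient simulates $m$ rounds of Rankin's iteration, with small errors, by fewer than $2^m$ steps in which carries are never multiplied together. The number of parameters is then only polynomial in $2^m$, so we can afford $\Omega(\log R)$ rounds, each gaining a power of $R$ in the exponent.

Several other ingredients have precedents. Green \cite{Green} and Hunter \cite{Hunter} combined quadratic forms on tori with randomness to bound off-diagonal van der Waerden numbers. To our understanding, randomly coloring the cells of a torus against a small family of cell patterns is also part of the approach in \cite{OpenAI}. Our labels come from generalized polynomials (see Bergelson and Leibman \cite{BL}), whose subword complexity was shown to be polynomial by Adamczewski and Konieczny \cite{AK}. We do not use the results of these papers.

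\subsection{Nearly consecutive sequences}

An increasing sequence of integers is {\it nearly consecutive} if each of its gaps is $1$ or $2$. The {\it gap number} $g(k;2)$ is the least $n$ such that all nearly consecutive sequences of length $n$ contain a $k$-term arithmetic progression. Brown and Hare \cite{BH} showed that it is at least exponential in $k$, and Alon and Zaks \cite{AZ} proved $g(k;2)\geq 2^{k-O(\sqrt k)}$. Fox and Schildkraut \cite{FS} recently improved this to $\Omega(2^k/k^2)$. They also noted that \cite{FH} implies super-exponential growth if gaps up to $5$ are allowed. We get a much larger bound already with gaps $1$ and $2$.

\begin{thm}\label{gap}
For $k$ sufficiently large, $g(k;2)>\exp(k^{(\log k)/75})$.
\end{thm}

\subsection{Polynomial images and discrepancy}

Both theorems follow from the next one, in which a single coloring also handles the images of $P$ under polynomials of growing degree.

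\begin{thm}\label{master}
Let $P$, $k$ and $R$ be as in Theorem \ref{gallai}, with $R$ sufficiently large. There is a red-blue coloring of $\Z$ with the following properties.
\begin{enumerate}
\item No two consecutive integers are both red.
\item The set $p(P)$ contains both colors for every nonconstant $p\in\Z[t]$ of degree at most $R^{1/1000}$ whose leading coefficient has absolute value at most $\exp(kR^{(\log R)/70})$.
\end{enumerate}
\end{thm}

Alternatively, the two colors can be made nearly balanced on each copy of $P$.

\begin{thm}\label{disc}
Let $0<\varepsilon<1/2$, and let $P$, $k$ and $R$ be as in Theorem \ref{gallai}, with $R$ sufficiently large in terms of $\varepsilon$. There is $f:\Z\to\{-1,1\}$ such that
$\left|\sum_{t\in P}f(x+dt)\right|\leq kR^{\varepsilon-1/2}$
for all integers $x$ and $d$ with $1\leq d\leq \exp(kR^{\varepsilon^2(\log R)/20})$.
\end{thm}

\noindent {\bf Organization.} Section \ref{sec:squares} contains the simulation of Rankin's iteration. We turn it into a labeling of the integers in Section \ref{sec:labels}, and deduce the four theorems in Section \ref{sec:bounds}.

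Logarithms are natural unless a base is shown. For real $x$, we write $\fr{x}$ for the element of $[-1/2,1/2)$ congruent to $x$ modulo $1$, and $\|x\|=|\fr{x}|$. The symbol $\equiv$ denotes congruence modulo $1$.

\section{Simulating iterated sums of squares}\label{sec:squares}

Throughout this section, fix integers $L\geq 20$, $m\geq 1$ and $b\geq 4$, and let $N_\ell=b^{4L^\ell}$. We construct a small family of functions of a real number $\theta$, at least one of which is noticeably far from zero whenever $\|\theta\|\geq 1/N_{2m}$.

For $2\leq \ell\leq 2m$, let $B=B_\ell=b^{L^{\ell-2}}$, so that
\[N_{\ell-2}=B^4,\qquad N_{\ell-1}=B^{4L},\qquad N_\ell=B^{4L^2}.\]
In this section, sums over $i$ range over $0\leq i<4L^2$. Let $\beta=\sum_i B^{2i}\leq N_\ell^2/15$, and define the $1$-periodic functions
\[\sigma_\ell(\xi)=\sum_i\fr{B^i\xi}^2,\qquad
T_\ell(\xi)=2\sum_i B^i\fr{B^i\xi}-\beta\fr{\xi}-\fr{\beta\xi}.\]

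The function $\sigma_\ell$ is one round of Rankin's iteration. It turns a very small number into a much larger one:
\begin{equation}\label{compress}
\textrm{if }\ 1/N_\ell\leq |Q|<1/N_{\ell-1},\ \textrm{ then }\ \sigma_\ell(Q)\geq 1/N_{\ell-2}.
\end{equation}
Indeed, $|Q|<1/(2B)$ and $B^{4L^2-1}|Q|\geq 1/B$. The least $i$ with $B^i|Q|\geq 1/(2B)$ therefore satisfies $i<4L^2$ and $B^i|Q|<1/2$, giving $\sigma_\ell(Q)\geq 1/(4B^2)\geq B^{-4}$.

The function $T_\ell$ is linear in the fractional parts. Let $C_\ell=\{1,B,\ldots,B^{4L^2-1},\beta\}$, a set with at most $5L^2$ elements. Then $T_\ell(\xi)=\sum_{c\in C_\ell}\mu_c\fr{c\xi}$ for integers $\mu_c$ (depending on $\ell$) with $\sum_c\mu_c c=2\beta-\beta-\beta=0$. Hence,
\begin{equation}\label{carries}
T_\ell(\xi)=-\sum_{c\in C_\ell}\mu_c\left(c\xi-\fr{c\xi}\right)
\end{equation}
is always an integer. Also, $|T_\ell(\xi)|\leq 2\beta\leq N_\ell^2$.

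The next lemma says that, modulo $1$, we can approximately multiply an integer $S$ by $\sigma_\ell(Q)$ by multiplying by $Q$, applying $T_\ell$, and multiplying by $Q$ again. There is a rough estimate for large $S$ and a precise estimate, with the opposite sign, for small $S$. The computation is a relative of the familiar identity $x\lfloor y\rfloor+y\lfloor x\rfloor\equiv xy-\{x\}\{y\}$.

\begin{lem}\label{square}
Let $S$ be an integer and $Q,\eta$ be real numbers. Let $\xi=QS+\eta$ and $Q'=\sigma_\ell(Q)$, and suppose $|Q|,|\xi|<1/2$.
\begin{enumerate}
\item We have $\|QT_\ell(\xi)+Q'S\|\leq 2L\sqrt{Q'}+|Q|+N_\ell^2|\eta|$.
\item If $|S|\sqrt{Q'}+N_\ell|\eta|<1/2$, then $\|QT_\ell(\xi)-Q'S\|\leq |Q|+2N_\ell^2|\eta|$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $z_i=\fr{B^iQ}$, $w_i=B^iQ-z_i\in\Z$, and $u_i=\fr{B^i\xi}$. Since $\fr{\xi}=\xi$,
\[QT_\ell(\xi)=2\sum_i(z_i+w_i)u_i-\beta Q\xi-Q\fr{\beta\xi}.\]
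As $w_i$ and $S$ are integers, we have
\[w_iu_i\equiv w_iB^i\xi\equiv Sw_iz_i+w_iB^i\eta\]
and
\[\beta Q\xi=S\sum_i(z_i+w_i)^2+\beta Q\eta\equiv Q'S+2S\sum_iw_iz_i+\beta Q\eta.\]
On substituting these, the terms $2S\sum_i w_iz_i$ cancel and we obtain
\begin{equation}\label{identity}
QT_\ell(\xi)\equiv 2\sum_iz_iu_i-Q'S+E,\qquad
E=\eta\Big(2\sum_iw_iB^i-\beta Q\Big)-Q\fr{\beta\xi}.
\end{equation}
Using $|w_i|\leq B^i$, we get $|E|\leq 3\beta|\eta|+|Q|\leq N_\ell^2|\eta|+|Q|$. Part 1 follows since, by the Cauchy--Schwarz inequality, $|2\sum_i z_iu_i|\leq\sum_i|z_i|\leq 2L\sqrt{Q'}$.

Under the assumption of part 2, $|Sz_i+B^i\eta|<1/2$, and so $u_i=Sz_i+B^i\eta$. Thus $2\sum_iz_iu_i$ differs from $2Q'S$ by at most $|\eta|\sum_iB^i\leq N_\ell|\eta|$, and part 2 also follows from \eqref{identity}.
\end{proof}

\subsection{Chains}

Call a sequence of integers $2m\geq\ell_0>\cdots>\ell_{r-1}\geq 2$ {\it admissible} if $r\geq 1$ and consecutive terms differ by at least $2$. There are at most $4^m$ admissible sequences, and each has $r\leq m$. Given one, let $W_0$ be the empty word and let $W_{j+1}$ be the concatenation $W_j\,\ell_j\,W_j$. Write $W_r=\lambda_1\lambda_2\cdots\lambda_{2^r-1}$.

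The {\it chain} of this admissible sequence consists of the integer-valued functions of $\theta$ given by
\begin{equation}\label{chain}
S_0=1,\qquad S_h=T_{\lambda_h}(\theta S_{h-1})\quad\textrm{for }1\leq h<2^r.
\end{equation}
For $1\leq h<2^r$ and $c\in C_{\lambda_h}$, the chain has a {\it coordinate} $y_{h,c}$ and an integer {\it carry} $w_{h,c}$, defined by
\[y_{h,c}=\fr{c\theta S_{h-1}},\qquad w_{h,c}=c\theta S_{h-1}-y_{h,c}.\]
By \eqref{carries}, $S_h=-\sum_c\mu_cw_{h,c}$. The goal of this section is the following lemma.

\begin{lem}\label{detect}
If $\|\theta\|\geq 1/N_{2m}$, then some coordinate $y$ of some chain satisfies $|y(\theta)|\geq 1/N_1$.
\end{lem}

Fix $\theta$ and an admissible sequence. For an integer $S$, let $U_j(S)$ be the integer obtained by running the recursion \eqref{chain} along the word $W_j$, starting from $S$ instead of $1$. Let $M_j(S)=\theta U_j(S)$. Then
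\begin{equation}\label{recursion}
M_0(S)=\theta S,\qquad M_{j+1}(S)=M_j\big(T_{\ell_j}(M_j(S))\big).
\end{equation}
We compare this with the true iteration, given by $Q_0=\fr{\theta}$ and $Q_{j+1}=\sigma_{\ell_j}(Q_j)$.

The error in the inner use of $M_j$ in \eqref{recursion} gets amplified, but its argument is small, so a precise estimate is available. The outer use has a large argument, but its error is not amplified, so a rough estimate suffices. This is why the following induction closes.

\begin{lem}\label{track}
Let $n_j=N_{\ell_j}$, and suppose $|Q_j|<n_j^{-1/L}$ for all $0\leq j<r$. For each $0\leq j<r$, there are signs $a_j,e_j\in\{-1,1\}$ such that every integer $S$ satisfies
\begin{align}
\|M_j(S)-a_jQ_jS\|&\leq n_j^{-1/(4L)} &&\textrm{if }|S|\leq n_j^2,\label{rough}\\
\|M_j(S)-e_jQ_jS\|&\leq n_j^{-4} &&\textrm{if }|S|\leq n_j^{2/L^2}.\label{precise}
\end{align}
\end{lem}
\begin{proof}
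For $j=0$, both left-hand sides vanish with $a_0=e_0=1$. Suppose the lemma holds for some $j<r-1$. Write $n=n_j$ and $\nu=n_{j+1}$. Admissibility gives $\nu\leq n^{1/L^2}$ and $n^{1/(4L)}\geq \nu^{1/(4L)}\geq b^L\geq 4L$.

Let $|S|\leq \nu^2$. As $\nu^2\leq n^{2/L^2}$, \eqref{precise} shows that $M_j(S)\equiv\xi$, where $\xi=Q_j(e_jS)+\eta$ and $|\eta|\leq n^{-4}$. Note that $|\xi|\leq n^{2/L^2-1/L}+n^{-4}<1/2$. The integer $T=T_{\ell_j}(\xi)$ satisfies $|T|\leq n^2$, so \eqref{recursion} and \eqref{rough} give
\[\|M_{j+1}(S)-a_jQ_jT\|\leq n^{-1/(4L)}.\]
We estimate $Q_jT$ by Lemma \ref{square}, with $e_jS$ in place of $S$. Since $L\geq 20$,
\[n^{-1/(4L)}+|Q_j|+2n^2|\eta|\leq 2n^{-1/(4L)}\leq 2\nu^{-L/4}\leq \nu^{-4}.\]
Part 1 of Lemma \ref{square} therefore yields
\[\|M_{j+1}(S)+a_je_jQ_{j+1}S\|\leq \nu^{-4}+2L\nu^{-1/(2L)}\leq \nu^{-1/(4L)}.\]
This is \eqref{rough} for $j+1$, with $a_{j+1}=-a_je_j$.

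If moreover $|S|\leq \nu^{2/L^2}$, then $|S|\sqrt{Q_{j+1}}+n|\eta|\leq \nu^{-1/(4L)}+n^{-3}<1/2$. Part 2 of Lemma \ref{square} then yields $\|M_{j+1}(S)-a_je_jQ_{j+1}S\|\leq \nu^{-4}$. This is \eqref{precise} for $j+1$, with $e_{j+1}=a_je_j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{detect}]
Let $Q_0=\fr{\theta}$. This is the coordinate $y_{1,1}$ of every chain, so we may assume $|Q_0|<1/N_1$. As long as $|Q_j|<1/N_1$, choose $\ell_j\geq 2$ with $1/N_{\ell_j}\leq |Q_j|<1/N_{\ell_j-1}$, and let $Q_{j+1}=\sigma_{\ell_j}(Q_j)$. We have $\ell_0\leq 2m$, and \eqref{compress} shows that $\ell_{j+1}\leq\ell_j-2$ whenever the process continues. So it stops, producing an admissible sequence $\ell_0,\ldots,\ell_{r-1}$ with $Q_r\geq 1/N_1$. This sequence satisfies the hypothesis of Lemma \ref{track}, as $N_{\ell-1}=N_\ell^{1/L}$.

Let $B=B_{\ell_{r-1}}$. Since $Q_r$ is a sum of $4L^2$ squares, there is $i<4L^2$ with $\|B^iQ_{r-1}\|\geq 1/(2L\sqrt{N_1})$. The number $y=\fr{B^iM_{r-1}(1)}$ is a coordinate of the chain, namely $y_{h,c}$ with $h=2^{r-1}$ and $c=B^i$. By \eqref{precise} with $S=1$,
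\[|y|\geq \frac{1}{2L\sqrt{N_1}}-B^in_{r-1}^{-4}\geq \frac{2}{N_1}-n_{r-1}^{-3}\geq\frac{1}{N_1},\]
where we used $\sqrt{N_1}=b^{2L}\geq 4L$.
\end{proof}

\section{A labeling with few repetitions and few patterns}\label{sec:labels}

This section is devoted to the following key lemma.

\begin{lem}\label{labeling}
Let $L\geq 20$, $H\geq 2$ and $m,s\geq 1$ be integers, and let $D=s2^m$. There is a map $\Phi$ from $\Z$ to a finite set with the following properties.
\begin{enumerate}
\item Let $p\in\Z[t]$ be nonconstant of degree at most $s$, with leading coefficient of absolute value at most $H^{L^{2m}}$. Then each label occurs fewer than $D$ times in $\Phi(p(0)),\ldots,\Phi(p(H))$.
\item As $p$ ranges over all of the polynomials in $\Z[t]$ of degree at most $s$, there are at most $H^{300L^5D^8}$ different sequences $\Phi(p(0)),\ldots,\Phi(p(H))$.
\end{enumerate}
\end{lem}

We use the chains of Section \ref{sec:squares} with $b=H^{D^3}$. Let $Y$ be the list of all coordinates of all chains, so $|Y|\leq 4^m\cdot 2^m\cdot 5L^2\leq 5L^2D^3$. Let $N=N_{2m}$ and $J=2N_1^2$. We define
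\[\Phi(x)=\Big(x \bmod 2,\ \big(\lfloor Jy(x/N)\rfloor\big)_{y\in Y}\Big).\]
Given $p$, we substitute $\theta=p(t)/N$ and view $S_h$, $y_{h,c}$ and $w_{h,c}$ as functions of $t\in\{0,\ldots,H\}$.

\subsection{Few repetitions}

Recall that the {\it divided difference} of order $j$ of a function $f$ at distinct points $t_0,\ldots,t_j$ is
\[\sum_{i=0}^j\frac{f(t_i)}{\prod_{i'\neq i}(t_i-t_{i'})}.\]
It is the coefficient of $t^j$ in the polynomial of degree at most $j$ interpolating $f$ at these points.

\begin{proof}[Proof of Lemma \ref{labeling}, part 1]
Let $p$ have degree $e$ and leading coefficient $a$. Suppose for contradiction that $\Phi(p(t))$ is constant on a set $X\subseteq\{0,\ldots,H\}$ of size $D$. Let $q$ be the product of the $\binom{D}{2}$ positive differences between elements of $X$. Then $q\leq H^{D^2/2}$, so $Dq^D\leq b$.

Consider divided differences of positive order at points of $X$. For an integer-valued function, they lie in $q^{-1}\Z$. For a coordinate, which varies by less than $1/J$ on $X$, they have absolute value at most $D/J<1/q$.

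{\bf Step 1: The carries are polynomials on $X$.} Fix a chain, and note that all of its indices $h$ satisfy $eh\leq s(2^m-1)\leq D-1$. We show by induction that $S_h$ agrees on $X$ with a polynomial of degree at most $eh$. This is clear for $h=0$. If it holds for $h-1$, then $c\theta S_{h-1}$ agrees on $X$ with a polynomial of degree at most $eh$. Every divided difference of order $eh+1$ of $w_{h,c}=c\theta S_{h-1}-y_{h,c}$ thus lies in $q^{-1}\Z$ and has absolute value less than $1/q$, so it vanishes. Hence $w_{h,c}$ agrees on $X$ with a polynomial of degree at most $eh$ (this is automatic if $eh=D-1$). So does $S_h=-\sum_c\mu_cw_{h,c}$.

Let $\tau_h$ and $\omega_{h,c}$ be the coefficients of $t^{eh}$ in the polynomials for $S_h$ and $w_{h,c}$. Then $\tau_0=1$, and taking divided differences of order $eh$ gives
\begin{equation}\label{leading}
q\omega_{h,c}\in\Z,\qquad \left|\frac{ca}{N}\tau_{h-1}-\omega_{h,c}\right|\leq \frac DJ,\qquad \tau_h=-\sum_c\mu_c\omega_{h,c}.
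\end{equation}

{\bf Step 2: Clearing denominators.} Let $\theta^*=qa/N$, which does not depend on the chain. We show by induction that $S_h(\theta^*)=q^h\tau_h$. If this holds for $h-1$, then by \eqref{leading}, the number $c\theta^*S_{h-1}(\theta^*)$ is within
\[q^hD/J\leq b/J<1/N_1\]
of the integer $q^h\omega_{h,c}$. Hence $|y_{h,c}(\theta^*)|<1/N_1$ and $w_{h,c}(\theta^*)=q^h\omega_{h,c}$, and therefore $S_h(\theta^*)=q^h\tau_h$.

We have shown that every coordinate of every chain is less than $1/N_1$ in absolute value at $\theta^*$. But $1\leq q|a|\leq b^{1+L^{2m}}\leq N/2$, so $\|\theta^*\|\geq 1/N$. This contradicts Lemma \ref{detect}.
\end{proof}

\subsection{Few patterns}

We use the standard bound on the number of regions of a hyperplane arrangement: given $M$ affine inequalities in at most $\rho$ real variables, the set of those that are satisfied can take at most $\sum_{i\leq\rho}\binom Mi\leq (M+1)^\rho$ values. The multipliers in a chain are huge, but we can reduce all coefficients modulo $1$ before applying this bound.

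\begin{proof}[Proof of Lemma \ref{labeling}, part 2]
Fix a chain. Given $p$, we define integer-valued functions $u_{h,c}$ on $\{0,\ldots,H\}$, for $c\in C_{\lambda_h}$, by induction on $h$. Let $V_h$ be the list of the functions
\[t^j\quad(0\leq j\leq sh)\qquad\textrm{and}\qquad t^ju_{g,c}(t)\quad(1\leq g\leq h,\ c\in C_{\lambda_g},\ 0\leq j\leq s(h-g)),\]
and let $V_h'$ be this list without the functions $u_{h,c}$. So $V_h'$ consists of the products $t^jv$ with $0\leq j\leq s$ and $v\in V_{h-1}$. These lists have length at most $D(1+5L^2h)\leq\rho:=5L^2D^2$.

We maintain that $S_h$ is an integer combination of $V_h$, and that all functions in $V_h$ are bounded in absolute value by $(2\rho H^s)^h$. Both statements hold for $h=0$. If they hold for $h-1$, then $c\theta S_{h-1}$ is a real combination of $V_h'$, as $\theta$ is a polynomial in $t$ of degree at most $s$. Separating the integer parts of the coefficients, we write
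\[c\theta S_{h-1}=F_{h,c}+Z_{h,c},\]
where $Z_{h,c}$ is an integer combination of $V_h'$ and $F_{h,c}$ is a combination of $V_h'$ with coefficients in $[0,1)$. Let $u_{h,c}=\lfloor F_{h,c}+1/2\rfloor$. Then
\[y_{h,c}=F_{h,c}-u_{h,c},\qquad w_{h,c}=Z_{h,c}+u_{h,c}.\]
Thus $S_h=-\sum_c\mu_cw_{h,c}$ is an integer combination of $V_h$. Also $|F_{h,c}|\leq\frac12(2\rho H^s)^h$, so $|u_{h,c}|\leq(2\rho H^s)^h$. This completes the induction.

We now record the functions $\lfloor JF_{h,c}\rfloor$ in order of increasing $h$. As $J$ is even, $\lfloor JF_{h,c}\rfloor$ determines $u_{h,c}$, and hence also $\lfloor Jy_{h,c}\rfloor$. In particular, $V_h'$ is determined by the earlier records. Let $A=(2\rho H)^D$, so $|F_{h,c}|\leq A$. Given $V_h'$, the function $\lfloor JF_{h,c}\rfloor$ is determined by which of the inequalities
\[JF_{h,c}(t)\geq i\qquad(0\leq t\leq H,\ i\in\Z,\ |i|\leq JA)\]
hold. These are fewer than $6HJA$ affine inequalities in the at most $\rho$ coefficients of $F_{h,c}$. So there are at most $(6HJA)^\rho$ possibilities for each record, given the earlier ones.

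We have $J=2H^{8LD^3}$ and $2\rho H=10L^2D^2H\leq H^{LD^2}$, so $6HJA\leq H^{10LD^3}$. There are $|Y|$ records over all chains, and at most $2^{s+1}$ possibilities for $p$ modulo $2$. The number of label sequences is therefore at most
\[2^{s+1}H^{10LD^3\cdot 5L^2D^2\cdot 5L^2D^3}\leq H^{300L^5D^8}.\qedhere\]
\end{proof}

\section{Lower bounds on Gallai numbers and gap numbers}\label{sec:bounds}

Translating the variable changes neither the degree nor the leading coefficient of a polynomial, so we may assume $P\subseteq\{0,\ldots,H\}$. Recall that $\log H=k/R$.

\begin{proof}[Proof of Theorem \ref{master}]
Let $\Phi$ be given by Lemma \ref{labeling} with
\[L=\lfloor R^{1/11}\rfloor,\qquad m=\lfloor(\log_2R)/18\rfloor,\qquad s=\lfloor R^{1/1000}\rfloor.\]
Since $\frac5{11}+\frac12+\frac9{1000}<1$ and $R$ is large, $L^5D^9\leq R/10^4$. Also, $\log(L^{2m})=(1-o(1))(\log R)^2/(99\log 2)$ as $R\to\infty$, and $99\log 2<69$. Hence,
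\[H^{L^{2m}}=\exp(kL^{2m}/R)\geq\exp\left(kR^{(\log R)/70}\right).\]
So part 1 of Lemma \ref{labeling} applies to each polynomial $p$ in the statement of the theorem, and also to $p+1$.

Independently give each label a uniformly random value $\chi\in\{0,1\}$. Color $x$ red if $\chi(\Phi(x))=1$ and $\chi(\Phi(x+1))=0$, and blue otherwise. Then two consecutive integers are never both red.

Fix $p$, and consider the $k$ pairs $\{\Phi(p(t)),\Phi(p(t)+1)\}$ with $t\in P$. The two labels in a pair are distinct, as $\Phi$ records parity. Each label lies in fewer than $2D$ of the pairs, so we can greedily choose at least $k/(4D)$ disjoint pairs. The corresponding integers $p(t)$ are red independently, each with probability $1/4$. The probability that $p(P)$ is monochromatic is thus at most
\[2(3/4)^{k/(4D)}\leq 2e^{-0.07k/D}.\]

This event depends on $p$ only through the label sequences of $p$ and $p+1$. By part 2 of Lemma \ref{labeling}, the number of different events to avoid is at most $H^{600L^5D^8}\leq e^{0.06k/D}$. As $k/D\geq (R\log 2)/D>6000$, the probability that one of them occurs is at most $2e^{-0.01k/D}<1$.
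\end{proof}

\begin{proof}[Proof of Theorems \ref{gallai} and \ref{gap}]
Let $\Lambda=\exp(kR^{(\log R)/70})$. A set $x+dP$ inside $[1,\Lambda]$ has $d\leq\Lambda$, so it is not monochromatic in the coloring of Theorem \ref{master}. This proves Theorem \ref{gallai}.

For Theorem \ref{gap}, take $P=\{0,\ldots,k-1\}$ and $n=\lfloor\exp(k^{(\log k)/75})\rfloor$. Then $R=k^{1-o(1)}$, so $\Lambda\geq 2n$ for large $k$. As no two consecutive integers are red, the first $n$ positive blue integers form a nearly consecutive sequence inside $[2n]$. This sequence has no $k$-term arithmetic progression.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}]
Apply Lemma \ref{labeling} with $L=\lfloor R^{2\varepsilon/11}\rfloor$, $m=\lfloor\varepsilon(\log_2R)/9\rfloor$ and $s=1$. For large $R$ we have $L^5D^9\leq R^{2\varepsilon}/1000$. Since $(99\log 2)/4<20$, we also have $H^{L^{2m}}\geq\exp(kR^{\varepsilon^2(\log R)/20})$.

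Give each label an independent uniformly random sign, and let $f(x)$ be the sign of $\Phi(x)$. For $x$ and $d$ as in the theorem, $\sum_{t\in P}f(x+dt)$ is a sum of independent signs with weights that are at most $D$ and add up to $k$. By Hoeffding's inequality, its absolute value exceeds $kR^{\varepsilon-1/2}$ with probability at most
\[2\exp\left(-\frac{k^2R^{2\varepsilon-1}}{2Dk}\right)=2H^{-R^{2\varepsilon}/(2D)}\leq 2H^{-500L^5D^8}.\]
A union bound over the at most $H^{300L^5D^8}$ label sequences completes the proof.
\end{proof}

\section{Concluding Remarks}

The results extend to patterns in higher dimensions. If $P\subseteq\{0,\ldots,H\}^n$ has $k$ points, then a random linear form with coefficients in $[k^2]$ is injective on $P$ with positive probability, and the image of $P$ has diameter at most $nk^2H$. Pulling back the coloring of Theorem \ref{master} shows that, whenever $nH=2^{o(k)}$, some two-coloring of $\Z^n$ has no monochromatic $x+dP$ with $1\leq d\leq 2^{\omega(k)}$.

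We leave two questions open. First, we do not know whether $G(P)$ is super-exponential for all $k$-point patterns. The remaining case is diameter $2^{\Theta(k)}$. There, even a single coordinate can display exponentially many label sequences on the copies of $P$, so our union bound gives no gain.

Second, we have not determined the order of growth of $w(k;2)$ or $g(k;2)$. Each round of the iteration doubles the degree of the carries, and this degree has to stay below $k$. Our method is therefore limited to $\log_2 k$ rounds, and to bounds of the form $\exp(k^{O(\log k)})$. It would be very interesting to know whether this is the truth. We made no attempt to optimize the constants in the exponents.

\end{document}
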